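\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fb}{\bar{\mathbb{F}}_p}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\lie}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{tr}

\begin{document}

\title[Sparse bilinear sums of trace functions]{Sparse bilinear sums of trace functions below the P\'olya--Vinogradov range}
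\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain a power saving for bilinear forms with kernel $K(ab)$, for a large class of trace functions $K$ modulo a prime $p$, when both variables run over sets of size $p^{1/2-\delta}$. The first set is arbitrary. The second is an arbitrary subset of an interval, or of a generalized arithmetic progression, of size $p^{1-\eps}$. In particular, Kloosterman sums of any rank satisfy the Sato--Tate law over such sets.
\end{abstract}

\maketitle

\section{Introduction}

The standard way to estimate a bilinear form whose kernel is a trace function $K$ modulo a prime $p$ is to apply the Cauchy--Schwarz inequality and then complete the sum. For $A\subset\Fp^\times$ and an interval $I$, this typically gives
\begin{equation}\label{eq-pv}
\sum_{b\in I}\Bigl|\sum_{a\in A}\alpha_aK(ab)\Bigr|^2
\ll (|I|+|A|p^{1/2}\log p)\|\alpha\|^2,
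\qquad \|\alpha\|^2=\sum_{a\in A}|\alpha_a|^2 .
\end{equation}
Logarithms of this kind can be dealt with. For sums in one variable, the sliding-sum method of Fouvry, Kowalski and Michel \cite{slide}, sharpened in \cite{short}, detects cancellation as soon as the length is a large multiple of $p^{1/2}$. The factor $p^{1/2}$ is a much more serious matter. If $|A|$ is about $p^{1/2}$, then \eqref{eq-pv} is no better than the bound obtained by extending the sum to all of $\Fp$, however short $I$ may be. It therefore says nothing about
\begin{equation}\label{eq-bil}
\sum_{a\in A}\sum_{b\in B}\alpha_a\beta_bK(ab)
\end{equation}
when $|A|,|B|\leq p^{1/2}$.

When $A$ and $B$ are \emph{full} intervals, this range was reached by Kowalski, Michel and Sawin \cite{KMS} for hyper-Kloosterman sums, and by Fouvry, Kowalski, Michel and Sawin \cite{FKMS} for many other trace functions. For general sets, Xi \cite{Xi} recovers the P\'olya--Vinogradov range, and goes below it for hyper-Kloosterman sums under an assumption of small doubling. These arguments go below the range by moving $B$ with additive shifts. We will show that $B$ need not be stable under shifts: it suffices that it be \emph{contained} in an interval of length $p^{1-\eps}$.

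By a \emph{sheaf} we mean a middle-extension $\ell$-adic sheaf on the affine line, pure of weight $0$. Its conductor is the sum of its rank, its number of singularities and its Swan conductors. For $n\geq2$, let $G_n=\mathrm{SU}_n$ if $n$ is odd and $G_n=\mathrm{USp}_n$ if $n$ is even. For $p$ odd and $x\in\Fp^\times$, Katz \cite{GKM} defines a conjugacy class $\theta_{n,p}(x)$ in $G_n$ with
$$
(-1)^{n-1}\Tr\theta_{n,p}(x)=\Kl_n(x)=p^{-(n-1)/2}
\sum_{t_1\cdots t_n=x}e\Bigl(\frac{t_1+\cdots+t_n}{p}\Bigr).
$$

\begin{theorem}[Sparse bilinear bound]\label{th-main}
Let $K$ be a function on $\Fp$ of one of the following kinds:
\par
\emph{(a)} the trace function of a geometrically irreducible sheaf of conductor $\leq c$, which is ramified at two or more points of $\Fb^\times$ and has no break equal to $1$ at $\infty$;
\par
\emph{(b)} $K(x)=\Tr\rho(\theta_{n,p}(x))$ and $K(0)=0$, where $\rho$ is a non-trivial irreducible representation of $G_n$.
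\par
Let $0<\eps\leq1$ and $\eta=\eps^2/1200$. For any set $A\subset\Fp^\times$, any complex numbers $\alpha_a$ and any arithmetic progression $I\subset\Fp$ with $|I|\leq p^{1-\eps}$, we have
\begin{equation}\label{eq-main}
\sum_{b\in I}\Bigl|\sum_{a\in A}\alpha_aK(ab)\Bigr|^2
\ll p^{-\eta}\,(p+|A|p^{1/2})\,\|\alpha\|^2 .
\end{equation}
The implied constant depends only on $\eps$ and on $c$, respectively $(n,\rho)$.
\end{theorem}

There is no assumption on the monodromy group in (a). For instance, it covers $K(x)=\chi(f(x))e(g(x)/p)$, for rational functions $f$ and $g$ of bounded degree, provided the associated sheaf has two non-zero finite singularities and $g$ does not have a simple pole at $\infty$.

\begin{corollary}[Subsets of generalized arithmetic progressions]\label{cor-gap}
Let $K$ and $\eps$ be as above, let $r\geq1$, and put $\delta=\eps^2/(4800r^2)$. Let $A\subset\Fp^\times$ be any set, and let $B$ be any subset of a proper generalized arithmetic progression of dimension $r$ and size $\leq p^{1-\eps}$. If
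$$
|A|\geq p^{1/2-\delta},\qquad |B|\geq p^{1/2-\delta},
$$
and $|\alpha_a|,|\beta_b|\leq1$, then the sum \eqref{eq-bil} is $\ll|A||B|p^{-\delta}$, where the constant also depends on $r$.
\end{corollary}

\begin{corollary}[Equidistribution]\label{cor-equi}
Fix $\eps$ and $r$. For each large prime $p$, let $A_p,B_p\subset\Fp^\times$ be as in Corollary \ref{cor-gap}, and let $(a,b)$ run over $A_p\times B_p$.
\par
\emph{(1)} Let $f\in\mathbb{Q}(X)$ have at least two distinct poles in $\mathbb{C}^\times$ and no simple pole at $\infty$. The fractional parts $\{f(ab)/p\}$, where defined, become equidistributed in $[0,1]$ as $p\to+\infty$.
\par
\emph{(2)} For every $n\geq2$, the classes $\theta_{n,p}(ab)$ become equidistributed for the Haar measure of $G_n$. In particular, the angles of the Kloosterman sums $S(a,b;p)$ satisfy the Sato--Tate law.
\end{corollary}

For two unrestricted sets, the last statement is due to Shparlinski \cite{Shp} when $|A_p||B_p|\geq p^{1+\eps}$; see also \cite{Xi}.

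The proof slides multiplicatively. Many dilates $hI$ fit into one fixed arc, so a failure of \eqref{eq-main} makes one fixed function of two variables large at many points $(a/h,a'/h)$. There are more than $p$ such points, by a power of $p$. On the other hand, the Riemann Hypothesis over finite fields shows that this function is large at not many more than $p$ points.

The first step (Section \ref{sec-method}) is a dual form of the amplification of Burgess, Karatsuba and Friedlander--Iwaniec \cite{FI}. The second (Sections \ref{sec-sep} and \ref{sec-prod}) uses Xu's idea of deriving a stratification from moments \cite{Xu}, as does \cite{FKMS}. Here it must be applied to a family of Fourier transforms whose monodromy groups we do not know. We avoid computing them by combining a Goursat-type argument with Shearer's inequality.

\begin{remark}
We do not solve the basic problem left by \cite{slide}, that of cancellation for a general trace function over a single interval shorter than $p^{1/2}$. (For function fields, see Sawin and Shusterman \cite{SS}.) Nor can we drop the condition on $B$: taking $A=B$ to be a subgroup of $\Fp^\times$, this would solve the corresponding problem for subgroups. For two unrestricted sets and the kernel $\chi(a+b)$, Cochrane \cite{Coc} has recently shown that the trivial bound is not attained once the sets have size $\gg p^{2/5}$, but this does not give cancellation.

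Some condition on $K$ is necessary: \eqref{eq-main} fails for $K(x)=e(x/p)$, with $\eps<1/2$, $A=[1,p^\eps/10]$ and $I=[1,p^{1-\eps}]$.
\end{remark}

Throughout, we may and do assume that $p$ is large in terms of the fixed parameters.

\section{Sliding by dilations}\label{sec-method}

For $K:\Fp\to\mathbb{C}$, a point $P=(x,y)\in(\Fp^\times)^2$ and $j\in\Fp$, let
$$
\varphi(P,j)=\frac1{\sqrt p}\sum_{b\in\Fp}K(xb)\overline{K(yb)}\,e\Bigl(\frac{jb}p\Bigr).
$$
We first isolate what is needed about these sums.

\begin{definition}[Condition $\mathcal M$]
A family of functions $K$ modulo primes \emph{satisfies $\mathcal M$} if $\|K\|_\infty\ll1$ and there are sets $\Lambda$ with $|\Lambda|\ll1$ such that the following hold uniformly in the family, where $X(\Fp)=\{(x,y)\in(\Fp^\times)^2\mid y/x\notin\Lambda\}$:
\par
(i) We have $\varphi(P,j)\ll1$ for $P\in X(\Fp)$ and $j\in\Fp$.
\par
(ii) For every even $m\geq2$ and every $\gamma>0$, with $J=p^{1/m}$ and any $|w_j|\leq1$, we have
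\begin{equation}\label{eq-M}
\sum_{P\in X(\Fp)}\Bigl|\frac1J\sum_{0<|j|\leq J}w_j\varphi(P,j)\Bigr|^{4m}\ll_{m,\gamma}p^{1+\gamma}.
\end{equation}
\end{definition}

\begin{theorem}\label{th-abs}
The bound \eqref{eq-main} holds for any family satisfying $\mathcal M$.
\end{theorem}

The reason why $A$ can be arbitrary is that a set of size $p^{1/2}$ cannot be almost invariant under multiplication by many small primes.

\begin{lemma}\label{lm-energy}
Let $k\geq2$, and let $\sH$ be a set of primes $\leq p^{1/k}$. For any $A\subset\Fp^\times$, we have
$$
\sum_{h,h'\in\sH}|h^{-1}A\cap h'^{-1}A|\leq k|A|^{1+1/k}|\sH|.
$$
\end{lemma}

\begin{proof}
Let $\mathbf E$ denote the average over the characters $\chi$ of $\Fp^\times$, and put $\chi(A)=\sum_{a\in A}\chi(a)$. The sum is $\mathbf E|\chi(A)\chi(\sH)|^2$. A product of $k$ elements of $\sH$ is less than $p$, so unique factorization gives $\mathbf E|\chi(\sH)|^{2k}\leq k!|\sH|^k$. By H\"older's inequality, the sum is at most
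$$
\bigl(\mathbf E|\chi(A)|^2\bigr)^{1-1/k}\bigl(|A|^2\,\mathbf E|\chi(\sH)|^{2k}\bigr)^{1/k}\leq k|A|^{1+1/k}|\sH|.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-abs}]
After dilating $A$, we can assume that $I$ is an interval, starting at $b_0$ say. Splitting $A$ into $O(1+|A|p^{-1/2})$ parts and using the Cauchy--Schwarz inequality, we can also assume that $|A|\leq p^{1/2}$. We must then show that the left-hand side $\Sigma$ of \eqref{eq-main} is $\ll p^{1-\eta}\|\alpha\|^2$. Put
$$
k=\lceil2/\eps\rceil,\qquad m=4k,\qquad J=p^{1/m},\qquad \tau=J^{-1/(8m)}.
$$
Since $k\leq3/\eps$, we have $\tau=p^{-1/(128k^2)}\leq p^{-\eta}$.

We begin by constructing a common majorant. By the pigeonhole principle, there are $t_0\in\mathbb R$ and a set $\sH$ of primes $h\leq J^4=p^{1/k}$ such that
$$
|\sH|\gg\frac{J^3}{\log p},\qquad
\Bigl\|\frac{hb_0}p-t_0\Bigr\|\leq\frac1{4J}\quad(h\in\sH),
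$$
where $\|t\|$ is the distance to the nearest integer. As $J^4p^{-\eps}\leq1/(4J)$, we have $\|hb/p-t_0\|\leq1/(2J)$ for all $b\in I$ and $h\in\sH$. With $L=\lfloor J\rfloor$, let
$$
F(t)=\frac4{L^2}\Bigl|\sum_{0\leq i<L}e(i(t-t_0))\Bigr|^2=\frac1J\sum_{|j|\leq J}w_je(jt).
$$
Then $|w_j|\leq8$, $F\geq0$, and $F(hb/p)\geq1$ for $b\in I$ and $h\in\sH$. Hence, for \emph{every} $h\in\sH$, we have
$$
\Sigma\leq\sum_{a,a'\in A}\alpha_a\overline{\alpha_{a'}}\sum_{b\in\Fp}F(b/p)K(ab/h)\overline{K(a'b/h)}.
$$
If $a'/a\in\Lambda$, we bound the inner sum by $O(\sum_bF(b/p))=O(p/J)$. Otherwise it equals $p^{1/2}(M(a/h,a'/h)+O(1/J))$, where
$$
M(P)=\frac1J\sum_{0<|j|\leq J}w_j\varphi(P,j)\ll1 .
$$
The function $M$ does not depend on $h$. Let $E$ be the set of $P\in X(\Fp)$ with $|M(P)|>\tau$, and let $N_h$ be the number of $P\in E$ with $hP\in A\times A$. Applying the Cauchy--Schwarz inequality to the sum over $(a,a')$, we get
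\begin{equation}\label{eq-sigma}
\Sigma\ll\Bigl(\frac pJ+p^{1/2}(p\tau^2+N_h)^{1/2}\Bigr)\|\alpha\|^2 .
\end{equation}

It remains to choose $h$. By \eqref{eq-M}, we have
$$
|E|\ll p^{1+\gamma}\tau^{-4m}=p^{1+\gamma}J^{1/2}.
$$
Let $\nu(P)$ be the number of $h\in\sH$ with $hP\in A\times A$. Since $|A|^{1/k}\leq J^2$, Lemma \ref{lm-energy} gives
$$
\sum_P\nu(P)^2=\sum_{h,h'\in\sH}|h^{-1}A\cap h'^{-1}A|^2\ll pJ^2|\sH|\ll\frac{p\log p}J|\sH|^2 .
$$
Therefore
$$
\frac1{|\sH|}\sum_{h\in\sH}N_h=\frac1{|\sH|}\sum_{P\in E}\nu(P)
\ll\Bigl(|E|\frac{p\log p}J\Bigr)^{1/2}\ll p^{1+\gamma}J^{-1/4}.
$$
For $\gamma$ small enough this is $\ll p\tau^2$. Thus $N_h\ll p\tau^2$ for some $h$, and \eqref{eq-sigma} gives $\Sigma\ll p\tau\|\alpha\|^2$.
\end{proof}

\section{Subsets of generalized arithmetic progressions}

We deduce the corollaries from Theorem \ref{th-main} before turning to the geometry.

\begin{proof}[Proof of Corollary \ref{cor-gap}]
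Let the progression consist of the elements $a_0+n_1a_1+\cdots+n_ra_r$ with $0\leq n_i<L_i$, so that $L_1\cdots L_r\leq p^{1-\eps}$. Cut the $i$-th factor of $(\mathbb R/\mathbb Z)^r$ into $\lfloor L_ip^{\eps/r}/2\rfloor$ equal arcs. This gives fewer than $p$ boxes, so there is $\xi\in\Fp^\times$ with $\|\xi a_i/p\|\ll p^{-\eps/r}/L_i$ for all $i$. Then $\xi B$ lies in an interval of length $O(p^{1-\eps/r})$, and $B$ is covered by $O(1)$ arithmetic progressions of length $\leq p^{1-\eps/r}$.

We apply the Cauchy--Schwarz inequality and Theorem \ref{th-main} with $\eps/r$ in place of $\eps$, so that $\eta=4\delta$. The sum is
$$
\ll|A||B|\,p^{-2\delta}\Bigl(\frac p{|A||B|}+\frac{p^{1/2}}{|B|}\Bigr)^{1/2}\ll|A||B|p^{-\delta}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-equi}]
By Weyl's criterion, it is enough to apply Corollary \ref{cor-gap} to the functions $e(hf(x)/p)$ for fixed $h\neq0$, which are of type (a) for large $p$, and to the functions of type (b).
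\end{proof}

\section{Trace functions: separating the parameters}\label{sec-sep}

Let $\sF$ be the sheaf attached to $K$ in Theorem \ref{th-main}, and let $U\subset\Gm$ be the largest open set where it is lisse. We replace $K$ by $0$ outside $U$. The difference is a bounded function supported on $O(1)$ points, for which the left-hand side of \eqref{eq-main} is $\ll|A|\|\alpha\|^2$, so this is harmless. It remains to check Condition $\mathcal M$.

In this section and the next, we exclude the case where $n=2$ and $\rho$ is the standard representation, which is treated in Section \ref{sec-kl}.

Let $\pi$ be the geometric fundamental group of $\Gm$, with fixed inertia subgroups at $0$ and $\infty$. For $p\nmid d$, let $\pi_d$ be the subgroup attached to the Kummer cover of degree $d$. These are exactly the open normal subgroups of index prime to $p$. Each $\pi_d$ contains the wild inertia groups, and each inertia group maps onto $\pi/\pi_d$.

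In a representation of dimension $<p$, a wild inertia group acts through a finite $p$-group, hence by a sum of characters. We call these the \emph{wild characters} of the representation, at $0$ or at $\infty$. We write $\sL_\psi$ for the Artin--Schreier sheaf of $\psi(x)=e(x/p)$.

We will use the following facts on the Fourier transform. Let $\sG$ be a sheaf over a finite field $\Fq$ of characteristic $p$, of bounded conductor. Assume that it has no geometric component $\sL_\psi(tb)$ with $t\in\Fb$, and no break $1$ at $\infty$. Its normalized Fourier transform $\hat\sG$, a sheaf in the variable $j$, is then lisse on $\Gm$, pure of weight $0$ and of bounded conductor. The geometric components of $\hat\sG$ are the transforms of those of $\sG$ (\cite[Ch.~8]{GKM}, \cite[\S7.3]{ESDE}). Laumon's principle of stationary phase gives two further properties.

\smallskip
(S1) If $\sG$ is ramified at $s\in\Fb$, then $\hat\sG$ has a wild character at $\infty$ of the form $\sL_\psi(sj)\,\omega$, where $\omega$ has break $<1$ (\cite[\S7.4]{ESDE}).

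(S2) If $\sG$ has the wild character $\sL_\psi(ub^{1/n})$ at $\infty$, with $u\neq0$ and $n\geq2$, then $\hat\sG$ has a wild character $\sL_\psi(vj^{-1/(n-1)})$ at $0$ with $v^{n-1}=\kappa u^n$, where $\kappa\in\Fp^\times$ depends only on $n$ (\cite[\S7.4]{ESDE} and \cite{Fu}). The phase is the critical value of $b\mapsto ub^{1/n}+jb$.

\smallskip
For $P=(x,y)\in(\Fb^\times)^2$, let $\sF_P$ be the middle extension of $[\times x]^*\sF\otimes[\times y]^*\sF^\vee$, and let $\sV_P=\hat\sF_P$. The next lemma says that $P$ can almost be recovered from any piece of $\sV_P$, even if this piece is known only up to a twist.

\begin{lemma}\label{lm-sep}
There is a Galois-stable set $\Lambda\subset\Fb^\times$ of bounded size such that the surface $X=\{(x,y)\in\Gm^2\mid y/x\notin\Lambda\}$ has the following properties.
\par
\emph{(1)} For $P\in X(\Fb)$, the sheaf $\sF_P$ has no geometric component $\sL_\psi(tb)$ and no break $1$ at $\infty$.
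\par
\emph{(2)} For any set $\Xi$ of characters, there are only $O(1)$ points $P\in X(\Fb)$ such that, for some $d$ and some irreducible $\pi_d$-subrepresentation $W$ of $\sV_P$, the set of wild characters of $\End(W)$ at $0$ and $\infty$ is $\Xi$.
\end{lemma}

\begin{proof}
We start with an observation for (2), where $\Xi$ necessarily has bounded size. The representation $W$ occurs in an irreducible component $\hat\sG$ of $\sV_P$, with $\sG$ a component of $\sF_P$. By Clifford's theorem, $\hat\sG$ is a sum of conjugates of $W$, and we can conjugate by elements of either inertia group. Hence
\begin{equation}\label{eq-clifford}
\text{every wild character of $\hat\sG$ has a conjugate under inertia occurring in $W$.}
\end{equation}
The forms of the characters in (S1) and (S2) are preserved by such conjugation.

\emph{Case} (a). As $p$ is large, the wild characters of $\sF$ at $\infty$ are of the form $\sL_\psi(R(b))$, where $R$ is a polynomial of bounded degree, without constant term, in a root of $b$ of bounded order (see \cite{Fu}). The break is the degree of $R$ in $b$. The wild characters of $\sF_P$ have phases $R(xb)-R'(yb)$. Such a phase has degree $\max(\deg R,\deg R')\neq1$ unless the leading terms cancel, and this happens for $O(1)$ values of $y/x$. We let $\Lambda$ consist of the values of $y/x$ for which a break $1$ occurs, together with all ratios of singularities of $\sF$ in $\Gm$.

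Let $P\in X(\Fb)$, and let $s\in\Fb^\times$ be a singularity of $\sF$. Consider the closed normal subgroup generated by inertia at $s/x$. It acts trivially on $[\times y]^*\sF^\vee$. It has no non-zero invariants on $[\times x]^*\sF$, since that sheaf is irreducible and ramified at $s/x$. So every component $\sG$ of $\sF_P$ is ramified at $s/x$, and similarly at $s/y$. This proves (1).

Now take two such singularities $s_1\neq s_2$. By (S1) and \eqref{eq-clifford}, the set $\Xi$ contains a character $\sL_\psi((s_1-s_2)j/x)\,\omega$ with $\omega$ of break $<1$. This character determines $x$. The same argument applies to $y$, and (2) follows.

\emph{Case} (b). The wild characters at $\infty$ of the Kloosterman sheaf are the $\sL_\psi(n\zeta b^{1/n})$ with $\zeta^n=1$ (\cite[Ch.~10]{GKM}). Those of $\sF$ are therefore the $\sL_\psi(zb^{1/n})$, for $z$ in a set $Z\subset\Fp(\mu_n)$ which is stable under $\mu_n$. The kernel of $\rho$ is central and wild inertia does not act by scalars, so $Z\neq\{0\}$. Thus $|Z|\geq3$ if $n\geq3$. If $n=2$, then $\rho$ is the $k$-th symmetric power for some $k\geq2$, and $|Z|=k+1\geq3$.

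For $y/x\neq\pm1$, the two dilates of the Kloosterman sheaf have the full product as joint geometric monodromy group (\cite[\S3]{products}). So $\sF_P$ is irreducible of rank $>1$, with breaks $\leq1/n$ at $\infty$. This gives (1) once $\pm1\in\Lambda$.

Fix $z\neq0$ in $Z$ and distinct $z_0,z_1,z_2\in Z$. Choose $n$-th roots of $x$ and $y$, and put
$$
u_i=zx^{1/n}-z_iy^{1/n}\qquad(i=0,1,2).
$$
Each $\sL_\psi(u_ib^{1/n})$ is a wild character of $\sF_P$, and
\begin{equation}\label{eq-linear}
(z_1-z_2)u_0+(z_2-z_0)u_1+(z_0-z_1)u_2=0 .
\end{equation}
The ratio $u_0/u_1$ is a non-constant fractional linear function of $y^{1/n}/x^{1/n}$. Hence the conditions $u_0u_1u_2\neq0$ and $u_0^n\neq u_1^n$ exclude $O(1)$ values of $y/x$, all in $\Fp(\mu_n)$. We let $\Lambda$ consist of $\pm1$, these values and their conjugates.

By (S2) and \eqref{eq-clifford}, $W$ has wild characters $\sL_\psi(v_ij^{-1/(n-1)})$ at $0$, with $v_i^{n-1}=\kappa u_i^n$. Given $\Xi$, there are $O(1)$ possibilities for the differences $d_i=v_i-v_0$, and $d_1\neq d_0=0$. Fix them. By \eqref{eq-linear}, $v_0$ is a root of the polynomial in $T$ obtained by multiplying the expressions
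$$
\sum_{i\bmod3}(z_{i+1}-z_{i+2})(T+d_i)^{(n-1)/n}
$$
over all choices of the three $n$-th roots. One of the $d_i$ differs from both others, and its term is the only one ramified at $T=-d_i$. So no factor vanishes identically, and the polynomial is non-zero, of bounded degree. This leaves $O(1)$ possibilities for $v_0$, hence for $(u_0,u_1)$, and hence for $P$.
\end{proof}

\begin{remark}
The rest of the proof uses only the conclusion of Lemma \ref{lm-sep}, which holds in other cases as well. For example, take the sheaf of the Legendre family of elliptic curves and $x\neq y$. Then $\sF_P$ is tame, irreducible and ramified at $0$, $1/x$ and $1/y$, and the argument of case (a) applies with $(s_1,s_2)=(1,0)$.
\end{remark}

\section{Trace functions: sums of products}\label{sec-prod}

For a power $q$ of $p$, let $K_q$ be the trace function of $\sF$ on $U(\Fq)$, extended by $0$. Define $\varphi_q(P,j)$ as before, with $K_q$, the factor $q^{-1/2}$ and the character $\psi\circ\Tr_{\Fq/\Fp}$. For $P\in X(\Fq)$, the function $-\varphi_q(P,\cdot)$ is the trace function of $\sV_P$ up to an error $O(q^{-1/2})$. In particular $\varphi_q(P,j)\ll1$, which is part (i) of Condition $\mathcal M$. We now fix $m$.

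\begin{proposition}\label{pr-diag}
For all but $O(q^{2m})$ tuples $(P_1,\ldots,P_{2m})\in X(\Fq)^{2m}$, we have
$$
\sum_{j\in\Fq^\times}\prod_{l=1}^m\varphi_q(P_l,j)\overline{\varphi_q(P_{l+m},j)}\ll q^{1/2}.
$$
\end{proposition}

\begin{proof}
Let $V_l$ be the representation of $\pi$ given by $\sV_{P_l}$ if $l\leq m$, and its dual if $l>m$. These are semisimple, of dimension at most some $N\ll1$. By Deligne's theorem \cite{Del}, the estimate holds unless $V_1\otimes\cdots\otimes V_{2m}$ has a non-zero invariant vector. We count the tuples for which it does.

First, there is $d$ such that each $V_l$ is a direct sum of $\pi_d$-representations which are irreducible under the Lie algebra of the monodromy group. Indeed, a subgroup of bounded index in $\pi$ stabilizes each isotypic component $W\otimes W'$ for the Lie algebra, where $W'$ is the multiplicity space. Its image in $\mathrm{PGL}(W')$ is finite. By Jordan's theorem, a further subgroup of bounded index preserves each line of some decomposition of $W'$ into lines. Finally, an open subgroup of bounded index contains a normal one of bounded index, and this is some $\pi_d$ because $p$ is large.

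We can thus find such summands $W_l\subset V_l$ whose tensor product has a non-zero $\pi_d$-invariant vector. Let $\lie$ be the Lie algebra of the Zariski closure of the image of $\pi_d$ in $\prod_l\mathrm{GL}(W_l)$. It is semisimple (\cite[1.3.9, 3.4.1]{Del}). Let $(\lie_\sigma)_{\sigma\in S}$ be its simple ideals, so that $|S|\ll1$, and let $S_l$ be the set of $\sigma$ such that $\lie_\sigma$ acts non-trivially on $W_l$.

\emph{Every $\sigma$ belongs to at least two of the sets $S_l$.} It belongs to one of them because $\lie$ acts faithfully on $\bigoplus W_l$. If $\sigma\in S_l$, then $\lie_\sigma$ has no invariants in the irreducible module $W_l$. If it acted trivially on all the other factors, the tensor product would have no invariants either.

Since $|S|<p$, the wild inertia groups normalize each $\lie_\sigma$. Let $\Xi_\sigma$ be the set of wild characters of $\lie_\sigma$. We make two observations, for each $l$.

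(A) \emph{Given $P_l$, there are $O(1)$ possibilities for $(\Xi_\sigma)_{\sigma\in S_l}$.} Indeed, for $\sigma\in S_l$, the ideal $\lie_\sigma$ embeds equivariantly in $\End(W_l)$, which is a summand of $\End(\sV_{P_l})$.

(B) \emph{Given $(\Xi_\sigma)_{\sigma\in S_l}$, there are $O(1)$ possibilities for $P_l$.} By Burnside's theorem, $\End(W_l)$ is spanned by products of at most $N^2$ elements of the ideals $\lie_\sigma$ with $\sigma\in S_l$. So its wild characters are products of at most $N^2$ elements of these sets $\Xi_\sigma$. This leaves $O(1)$ possibilities for its set of wild characters, and Lemma \ref{lm-sep} (2) applies, to $W_l$ or to its dual.

There are $O(1)$ possible configurations $(S,(S_l))$, and we fix one. Let $\Omega$ be the finite set of families $(\Xi_\sigma)_{\sigma\in S}$ arising from tuples in $X(\Fq)^{2m}$ with this configuration, and let $\Omega_l$ be its projection to the coordinates in $S_l$. By (A), we have $|\Omega_l|\ll q^2$. Since the sets $S_l$ cover each coordinate at least twice, Shearer's inequality \cite{CGFS} gives
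$$
|\Omega|^2\leq\prod_{l=1}^{2m}|\Omega_l|\ll q^{4m}.
$$
By (B), each element of $\Omega$ comes from $O(1)$ tuples, and the result follows.
\end{proof}

For $\mathbf j\in(\Fq^\times)^{4m}$, let
$$
T_q(\mathbf j)=\sum_{P\in X(\Fq)}\prod_{i=1}^{2m}\varphi_q(P,j_i)\overline{\varphi_q(P,j_{i+2m})}.
$$
Exchanging the order of summation and using Proposition \ref{pr-diag}, we find that
\begin{equation}\label{eq-moment}
\sum_{\mathbf j}|T_q(\mathbf j)|^{2m}
=\sum_{P_1,\ldots,P_{2m}}\Bigl|\sum_{j\in\Fq^\times}\prod_{l=1}^m\varphi_q(P_l,j)\overline{\varphi_q(P_{l+m},j)}\Bigr|^{4m}\ll q^{6m}.
\end{equation}
The next step is the form of Xu's argument \cite{Xu} that we need.

\begin{proposition}\label{pr-strat}
We have $T_p(\mathbf j)\ll p$ for all $\mathbf j$ outside a closed subvariety of $\Gm^{4m}$ of dimension $\leq3m$ and bounded degree.
\end{proposition}

\begin{proof}
By the trace formula, the functions $T_q$ are the trace functions of one complex on $\Gm^{4m}$ over $\Fp$. It is built from $\sF|_U$, $\sL_\psi$ and their duals by a bounded number of pullbacks, tensor products and direct images with compact support, along maps of bounded degree, and a Tate twist. It is mixed with integral weights (\cite[3.3.1]{Del}), and has bounded complexity (\cite[Th.~6.8]{QST}).

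Repeated use of \cite[Th.~6.23]{QST} partitions $\Gm^{4m}$ into $O(1)$ smooth irreducible locally closed subvarieties $Y$ over $\Fp$, of bounded degree, on which the cohomology sheaves are lisse of bounded total rank. It is enough to prove that $T_p\ll p$ on $Y(\Fp)$ when $\dim Y>3m$. We may assume that $Y(\Fp)$ is not empty, so that $Y$ is geometrically irreducible.

The irreducible constituents of the cohomology sheaves on $Y$ are pure. Let $D$ be the factorial of the total rank, and take $q=p^{1+Dt}$ with $t\geq0$. A constituent which is not geometrically irreducible is induced from a non-trivial constant field extension of degree dividing $D$, so its trace vanishes on $Y(\Fq)$. Grouping the others by geometric isomorphism class, we obtain
$$
T_q=\sum_i\beta_i(t)f_{i,q}\ \text{ on }Y(\Fq),\qquad
\beta_i(t)=\sum_{\lambda}\pm\lambda^{1+Dt}.
$$
Here the $f_{i,q}$ are the trace functions of lisse sheaves of weight $0$, geometrically irreducible and pairwise geometrically non-isomorphic. All sums have $O(1)$ terms, and each $|\lambda|$ is an integral power of $p^{1/2}$.

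Let $t\to+\infty$, with $p$ fixed. Deligne's theorem, H\"older's inequality and \eqref{eq-moment} give
$$
(1+o(1))\sum_i|\beta_i(t)|^2=\frac1{|Y(\Fq)|}\sum_{\mathbf j\in Y(\Fq)}|T_q(\mathbf j)|^2
\ll q^{(6m-\dim Y)/m}=o(q^3).
$$
In $\beta_i(t)$, collect the terms according to the value of $\lambda^D$. A finite sum of distinct exponentials in $t$, with non-zero coefficients, has the order of magnitude of its largest term for infinitely many $t$. Since $\beta_i(t)=o(q^{3/2})$, every group of terms with $|\lambda|\geq p^{3/2}$ must cancel identically. The remaining terms have $|\lambda|\leq p$. Taking $t=0$, we get $\beta_i(0)\ll p$, and hence $T_p\ll p$ on $Y(\Fp)$.
\end{proof}

We can now prove \eqref{eq-M}. A variety of bounded degree and dimension $\leq3m$ contains $O(J^{3m})$ points of the box $0<|j_i|\leq J$. At these points we use the trivial bound $T_p\ll p^2$. Expanding the power, the left-hand side of \eqref{eq-M} is therefore at most
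$$
J^{-4m}\sum_{0<|j_i|\leq J}|T_p(\mathbf j)|\ll p+p^2J^{-m}\ll p .
$$
With Theorem \ref{th-abs}, this proves Theorem \ref{th-main} in all cases but one.

\section{The special case of classical Kloosterman sums}\label{sec-kl}

For $K=\pm\Kl_2$, Lemma \ref{lm-sep} (2) is false, because $\sV_P$ depends only on $xy$ up to a twist. However, the correlation sums can be computed exactly. Opening the Kloosterman sums, we have
$$
p^{1/2}\varphi(P,j)=\sum_{\substack{t,t'\in\Fp^\times\\xt+yt'+j=0}}e\Bigl(\frac{\bar t+\bar t'}p\Bigr)+O(1),
$$
where the bar denotes the inverse modulo $p$. If $j=0$ and $x\neq y$, this is $O(1)$. If $j\neq0$, the solutions are given by $\bar t=-x\bar j(1+w)$ and $\bar t'=-y\bar j(1+\bar w)$, with $w\neq0,-1$. Hence
$$
\varphi(P,j)=e\Bigl(-\frac{(x+y)\bar j}p\Bigr)\Kl_2(xy\bar j^2)+O(p^{-1/2}).
$$
By Weil's bound, part (i) of Condition $\mathcal M$ holds with $\Lambda=\{1\}$.

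For part (ii), note that the map $(x,y)\mapsto(s,z)=(x+y,xy)$ is at most two-to-one. We extend the sum to all $(s,z)\in\Fp\times\Fp^\times$, expand the power and sum over $s$. The left-hand side of \eqref{eq-M} is then
\begin{equation}\label{eq-kl}
\ll1+pJ^{-4m}\sum_{\mathbf j}\Bigl|\sum_{z\in\Fp^\times}\prod_{i=1}^{4m}\Kl_2(z\bar j_i^2)\Bigr|,
\end{equation}
where $\mathbf j$ runs over the solutions, with $0<|j_i|\leq J$, of
$$
\bar j_1+\cdots+\bar j_{2m}\equiv\bar j_{2m+1}+\cdots+\bar j_{4m}\pmod p .
$$
The sum over $z$ is $\ll p^{1/2}$ unless each value $|j_i|$ occurs an even number of times (\cite[\S3]{products}). There are $O(J^{2m})$ tuples of the latter kind, and they contribute $O(1)$ to \eqref{eq-kl}.

We count the solutions by Karatsuba's method \cite{Kar}. Let $R_{4m}$ be their number, and let $R_m$ be the corresponding number with $m/2$ variables on each side. Orthogonality of additive characters gives $R_{4m}\leq(2J)^{3m}R_m$.

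With $m$ variables, clearing denominators produces an integer of size at most $mJ^{m-1}<p$, so the congruence is an equality of rational numbers. Any prime dividing one $j_i$ must then divide another. Thus $|j_1\cdots j_m|$ is a squarefull integer $\leq p$. There are $O(p^{1/2})$ of these, and the divisor bound gives $R_m\ll p^{1/2+\gamma}$.

It follows that \eqref{eq-kl} is
$$
\ll1+pJ^{-4m}\cdot J^{3m}p^{1/2+\gamma}\cdot p^{1/2}\ll p^{1+\gamma}.
$$
Condition $\mathcal M$ therefore holds in this case too, and the proof of Theorem \ref{th-main} is complete.

\end{document}
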